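\documentclass[11pt]{amsart}
\usepackage{fullpage, amsmath, amsthm, amssymb, enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Rb}{\overline{\mathbb{R}^n}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Extending entire functions to quasiregular mappings of space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the extension problem for quasiregular mappings of the plane. For every $n\ge3$, each entire function is the restriction to $\C$ of a quasiregular self-map of $\R^n$ whose dilatation is bounded in terms of $n$ alone. Consequently every quasiregular map of $\R^2$ extends to one of $\R^3$, quantitatively. Meromorphic functions extend without new poles, and rational maps extend to the $n$-sphere with dilatation independent of the degree. The main tool is an interpolation in a half-space between prescribed boundary values and a rapidly oscillating map of Zorich type, which allows poles to be removed from a quasimeromorphic map.
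\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Every quasiconformal self-map of $\R^m$ extends to a quasiconformal self-map of $\R^{m+1}$. This was proved by Beurling and Ahlfors \cite{BA} for quasisymmetric maps of the line, by Ahlfors \cite{Ahl} for $m=2$, by Carleson \cite{Car} for $m=3$, and by Tukia and V\"ais\"al\"a \cite{TV} in general. The extension problem for quasiregular maps asks whether injectivity can be dropped. In the plane, Sto\"ilow factorization and Ahlfors' theorem reduce it to the following question.
\begin{center}
\emph{Is every entire function the restriction of a quasiregular map $\R^3\to\R^3$?}
\end{center}

Several elementary functions have quasiregular counterparts in space. These include the Zorich maps for the exponential \cite[I.3.3]{Ric}, Mayer's power maps \cite{May}, and analogues of the sine and the tangent \cite{BE11,FN}. All are built by repeated reflection, and so rely on the symmetries of the function concerned.

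More is known in finite degree. Berstein and Edmonds \cite{BE79} proved extension theorems for branched coverings of surfaces, and Pankka and Wu \cite{PW} developed a theory for cubical Alexander maps in higher dimensions. A rational map has a quasiregular extension to space with dilatation depending on the map. We refer to Martin \cite{Mar} for this, and to \cite{Mar} and Meyer and M\"unch \cite{MM} for extensions whose iterates have uniformly bounded dilatation. To our knowledge, the question above has remained open, as has the question of whether rational maps extend with a dilatation bound independent of the degree.

There are two difficulties. A transcendental function may have critical points of unbounded multiplicity, arranged in arbitrary clusters, so the compactness on which quasiconformal extension rests is missing. Also, the general method for building non-injective maps in space, which goes back to Alexander \cite{Ale}, creates poles.

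Our starting point is the interpolation of Burkart, Fletcher and Nicks \cite{BFN} between power maps of different degrees in $\R^3$, which has its roots in planar folding \cite{Bis,BL}. They slit a slab along the walls of the Zorich grid and open the resulting flaps into new cells. This raises the frequency of a map across a thin layer, with a dilatation that does not depend on the frequency. We open the same walls in order to pass from essentially arbitrary boundary values to a map of Zorich type.

\subsection{Statement of results}

We identify $\C$ with $\R^2\times\{0\}\subset\R^n$ and write $\Rb=\R^n\cup\{\infty\}$. Our main result answers both questions, and does so for every dimension of the ambient space.

\begin{theorem}\label{thm:main}
For each $n\ge3$ there is a constant $K_n$ with the following properties.
\begin{enumerate}[(a)]
\item Every non-constant entire function extends to a $K_n$-quasiregular map $\R^n\to\R^n$.
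\item Every non-constant meromorphic function on $\C$ extends to a $K_n$-quasimeromorphic map $\R^n\to\Rb$ which has no poles outside $\C$.
\item Every non-constant rational map extends to a $K_n$-quasiregular map $\Rb\to\Rb$.
\end{enumerate}
\end{theorem}

Nothing is assumed about the growth of the function or about its critical points. In particular, the dynamics of any entire function occurs on an invariant plane of a $K_3$-quasiregular map of $\R^3$. We also obtain Ahlfors' theorem without the hypothesis of injectivity.

\begin{corollary}\label{cor:qr}
For $n\ge 3$, every $K$-quasiregular map $\R^2\to\R^2$ extends to a $K'$-quasiregular map $\R^n\to\R^n$, where $K'$ depends only on $K$ and $n$.
\end{corollary}

To state the interpolation result, let $\HH=\{x\in\R^n:x_n\ge0\}$. For an invertible matrix $B$ and a $C^2$ local diffeomorphism $T$, put
\[ \kappa(B)=\|B\|\,\|B^{-1}\|, \qquad \nu(T)=\|(DT)^{-1}\|\,\|D^2T\|. \]

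\begin{theorem}\label{thm:interp}
Let $T$ be an orientation-preserving $C^2$ local diffeomorphism from a neighbourhood of $\partial\HH$ into $\R^n$. Suppose that $\kappa(DT)\le\kappa_0$ on $\partial\HH$ and that $\nu(T)$ is bounded on $\partial\HH$. Then there is a locally Lipschitz map $E:\HH\to\R^n$ which equals $T$ on $\partial\HH$ and satisfies
\[ \det DE>0 \quad\text{and}\quad \kappa(DE)\le C\kappa_0 \]
almost everywhere. The constant $C$ depends only on $n$.
\end{theorem}

It is essential that $C$ does not depend on the bound for $\nu(T)$. Note also that $E$ is finite, even when $T$ is the restriction of a map with a pole in $\HH$.

Theorem~\ref{thm:interp} is proved in section~\ref{sec:interp}, and is used to remove poles in section~\ref{sec:poles}. In section~\ref{sec:ext} we prove Theorem~\ref{thm:main}: we place a power map at each critical point, fill the rest of space by Alexander's method, and remove the poles that this creates. Section~\ref{sec:imm} applies the same method to immersions.

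\section{Preliminaries}

From now on $n\ge3$. Unless we say otherwise, $C$ denotes a constant which depends only on $n$ and may change from line to line. Two quantities are \emph{comparable} if their ratio lies between $1/C$ and $C$.

\subsection{Quasiregular maps}\label{sec:qr}

Our reference for quasiregular and quasimeromorphic maps is \cite{Ric}. A locally Lipschitz map $f$ with $\det Df>0$ and $\kappa(Df)\le\kappa_0$ almost everywhere is $\kappa_0^{n-1}$-quasiregular. The branch set $\mathcal B(f)$ is the closed set where $f$ is not a local homeomorphism, and we call a pole \emph{simple} if it is not in $\mathcal B(f)$. We use three standard facts.
\begin{itemize}
\item If $f$ is non-constant and quasimeromorphic, then $\mathcal B(f)$ has topological dimension at most $n-2$. Hence it is nowhere dense and disconnects no domain \cite[I.4]{Ric}.
\item A non-constant $K$-quasiregular map $\C\to\C$ has the form $f\circ\psi$, where $f$ is entire and $\psi:\C\to\C$ is $K$-quasiconformal.
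\item A $K$-quasiconformal self-map of $\C$ extends to a quasiconformal self-map of $\R^n$, with dilatation depending only on $K$ and $n$. This follows by applying \cite{TV} repeatedly.
\end{itemize}

\subsection{Triangulations}

For $k\in\Z$, the hyperplanes
\[ \{x_i=c\},\qquad \{x_i+x_j=c\},\qquad\{x_i-x_j=c\},\qquad\text{where } i\ne j \text{ and } c\in2^{-k}\Z, \]
cut $\R^n$ into convex polytopes. We call these polytopes, and their closed faces of all dimensions, the \emph{faces of level $k$}. We need the following form of the Whitney triangulation.

\begin{lemma}\label{lem:tri}
Let $\eta:\R^n\to(0,\infty)$ be continuous. There is a locally finite triangulation of $\R^n$ such that:
\begin{enumerate}[(i)]
\item its simplices belong to a finite set of similarity classes depending only on $n$, and $n$-simplices which meet have comparable diameters;
\item $\diam\sigma\le\eta(x)$ for each simplex $\sigma$ and each $x\in\sigma$;
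\item if $\eta(x)\le2^{-k}$ for some $x\in\sigma$, then $\sigma$ lies in a face of level $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
After decreasing $\eta$, we may assume that it is bounded and $\frac1{10}$-Lipschitz. Take the maximal dyadic cubes $Q$ with $\diam Q\le\min_Q\eta$. They tile $\R^n$, and maximality gives $\eta<3\diam Q$ on $Q$. So the side lengths of two cubes which meet differ by a factor of at most $2$. Triangulate the faces of these cubes in order of increasing dimension: if a face is not a union of smaller faces of the same dimension, cone its triangulated boundary from its centre. Up to similarity only finitely many patterns occur in a cube, and (i) and (ii) follow.

For (iii), consider a face of a dyadic cube of side $s\le2^{-k}$, and let $c\in 2^{-k}\Z$. On this face, the range of $x_i-c$ or of $x_i\pm x_j-c$ is an interval of length at most $2s$ with endpoints in $s\Z$. If such a function changes sign on the face, it therefore vanishes at the centre. By induction on the dimension, it does not change sign on any simplex in the face.
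\end{proof}

\subsection{Power maps}

We use a variant of Mayer's power maps \cite{May} which preserves $\C$ and is adapted to the faces above. The function
\[ a(s)=\frac{\sin(\pi s/2)}{|\sin(\pi s/2)|+\cos(\pi s/2)} \]
is an odd, increasing, bi-Lipschitz self-map of $[-1,1]$, and is smooth on $[-1,0]$ and on $[0,1]$. For $(x_1,x_3,\dots,x_n)\in[-1,1]^{n-1}$, let $h(x_1,x_3,\dots,x_n)$ be the unit vector in the direction of
\[ \Big(a(x_1),\ 1-\max_{i\ne2}|a(x_i)|,\ a(x_3),\dots,a(x_n)\Big). \]
Then $h$ is a bi-Lipschitz map onto the hemisphere $\{|y|=1,\ y_2\ge0\}$. As in the construction of a Zorich map, extend $h$ to $\R^{n-1}$ by reflecting in the hyperplanes $\{x_i=\text{odd integer}\}$ in the domain and in $\{y_2=0\}$ in the range. For all $s\in\R$ we have
\begin{equation}\label{eq:h}
h(s,0,\dots,0)=(\sin(\pi s/2),\cos(\pi s/2),0,\dots,0).
\end{equation}

For $d\in\N$, let $d'$ be whichever of $d$ and $d+1$ is odd, and define the convex body
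\[ D_d=\{x\in\R^n: |x_1|+|x_2|\le d,\ \ |x_i|+|x_2|\le d' \text{ for } 3\le i\le n\}. \]
Also define $\varphi:\C\to\C$ by $\varphi(0)=0$ and
\[ \varphi(x_1,x_2)=r\exp\big(\pm\tfrac{\pi i}{2}(1-x_1/r)\big),\qquad r=|x_1|+|x_2|, \]
where the sign is that of $x_2$. This is an orientation-preserving bi-Lipschitz map, homogeneous of degree one, and smooth on each closed quadrant away from the origin.

\begin{lemma}\label{lem:power}
For each $d\in\N$ there is a locally Lipschitz map $P_d:\R^n\to\R^n$ such that:
\begin{enumerate}[(i)]
\item $|P_d(r\xi)|=r^d$ for $r\ge0$ and $\xi\in\partial D_d$;
\item almost everywhere, $DP_d(r\xi)$ has positive determinant and all its singular values are comparable to $r^{d-1}$;
\item $P_d(z)=\varphi(z/d)^d$ for $z\in\C$;
\item $P_d$ is smooth and $C$-bi-Lipschitz on each face of level $0$ contained in $\partial D_d$.
\end{enumerate}
In particular, $P_d$ is $C$-quasiregular.
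\end{lemma}

\begin{proof}
The part of $\partial D_d$ where $x_2\ge0$ is the graph of a $1$-Lipschitz function over the box $[-d,d]\times[-d',d']^{n-2}$. On this graph put
\[ b(x)=h(x_1-d+1,x_3,\dots,x_n). \]
On the boundary of the box one of the arguments of $h$ is an odd integer, so there $b$ takes values in $\{y_2=0\}$. We may thus extend $b$ to $\partial D_d$ by reflecting in $\{x_2=0\}$ and $\{y_2=0\}$. Set $P_d(r\xi)=r^db(\xi)$. Properties (i) and (iv) follow from the definition of $h$, and (iii) follows from \eqref{eq:h}.

The body $D_d$ is convex and lies between the balls of radii $d/2$ and $Cd$ about the origin. Hence, along a curve $x=r\xi$, the speed $|\dot x|$ is comparable to $d|\dot r|+r|\dot\xi|$. The velocity of the image curve is the sum of the orthogonal vectors $d\,r^{d-1}\dot r\,b(\xi)$ and $r^dDb(\xi)\dot\xi$. This gives the bounds in (ii). The determinant is positive over the cell on which $h$ was first defined. Each reflection in the domain is matched by one in the range, so it is positive over every cell.
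\end{proof}

\section{Quasiregular interpolation}\label{sec:interp}

We first prove Theorem~\ref{thm:interp} when $T$ is the identity, with estimates. As in \cite{BFN}, we open the walls $\{x_i=\text{odd integer}\}$ to make room for new cells. Here each wall is widened into a wedge, which is folded back over its neighbours, so that no gap is left to close. In dimension three, a map of transcendental type which is the identity in a half-space was constructed earlier by Nicks and Sixsmith \cite{NS}.

For $x\in\HH$ write $x'=(x_1,\dots,x_{n-1},0)$.

\begin{lemma}\label{lem:N}
There is a locally Lipschitz map $N:\HH\to\R^n$ such that:
\begin{enumerate}[(i)]
\item $N$ is the identity on $\partial\HH$;
\item $|N(x)-x'|\le Ce^{x_n}$;
\item almost everywhere, $DN(x)$ has positive determinant and all its singular values are comparable to $e^{x_n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $t=x_n$ and $R=(e^t-1)/2$. For $m\in\Z$ let
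\[ I_m(t)=\Big\{s\in\R: |s-m|\le\frac{1+(-1)^me^{-t}}2\Big\},\qquad
J_m=\begin{cases}[m-1,m+1], & m\text{ even},\\ \{m\}, & m\text{ odd}.\end{cases} \]
For each $t\ge0$ the intervals $I_m(t)$ tile $\R$. Those with $m$ odd are single points when $t=0$. Define
\[ \zeta_t(s)=m+(-1)^me^t(s-m)\qquad\text{for } s\in I_m(t). \]
If $m$ is even, then at the common endpoint of $I_m(t)$ and $I_{m\pm1}(t)$ both formulas give $m\pm(1+R)$. So $\zeta_t(s)$ is continuous in $(s,t)$, and $\zeta_0$ is the identity. Moreover,
\begin{equation}\label{eq:zeta}
\dist(\zeta_t(s),J_m)\le R\quad\text{for } s\in I_m(t),\text{ with equality at the endpoints of } I_m(t).
\end{equation}

For $\mathbf m=(m_1,\dots,m_{n-1})\in\Z^{n-1}$, consider the cell
\[ W_{\mathbf m}=\{x\in\HH: x_i\in I_{m_i}(x_n)\text{ for } 1\le i\le n-1\}, \]
and let $\epsilon=(-1)^{m_1+\dots+m_{n-1}}$. On $W_{\mathbf m}$ we define $N(x)=y$ by
\[ y_i=\zeta_t(x_i)\quad\text{for } i<n,\qquad y_n=\epsilon\Big(R-\max_{i<n}\dist(y_i,J_{m_i})\Big). \]
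By \eqref{eq:zeta}, $y_n=0$ wherever two cells meet. Thus $N$ is well defined and continuous. Near each point it is a continuous selection from finitely many Lipschitz maps, so it is locally Lipschitz. Properties (i) and (ii) are immediate.

On $W_{\mathbf m}$, the map $N$ is the composition of $x\mapsto(y_1,\dots,y_{n-1},\epsilon R)$ with the shear
\[ (y_1,\dots,y_{n-1},s)\mapsto\Big(y_1,\dots,y_{n-1},\ s-\epsilon\max_{i<n}\dist(y_i,J_{m_i})\Big). \]
The derivative of the first map is triangular, has entries of modulus at most $e^t$, and has determinant $\epsilon e^{(n-1)t}\cdot\epsilon e^t/2=e^{nt}/2$. The shear is $2$-Lipschitz and has Jacobian $1$ almost everywhere. Hence $\|DN\|\le Ce^t$ and $\det DN=e^{nt}/2$ almost everywhere, which gives (iii).
\end{proof}

For general boundary values, we write a small-scale copy of $N$ in the moving frame $DT$.

\begin{proof}[Proof of Theorem~\ref{thm:interp}]
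Let $\nu_0$ be a bound for $\nu(T)$ on $\partial\HH$. For $\delta>0$ define
\[ E(x)=T(x')+DT(x')\big(\delta N(x/\delta)-x'\big). \]
This map is locally Lipschitz, and equals $T$ on $\partial\HH$ by Lemma~\ref{lem:N}(i). On differentiating, the contributions of $T(x')$ and $-x'$ cancel. Thus, almost everywhere,
\[ DE(x)=DT(x')\big(DN(x/\delta)+S(x)\big), \]
where, for $v\in\R^n$,
\[ S(x)v=DT(x')^{-1}\,D^2T(x')\big(v',\,\delta N(x/\delta)-x'\big). \]
By Lemma~\ref{lem:N}(ii) we have $\|S(x)\|\le C\nu_0\delta\, e^{x_n/\delta}$. By Lemma~\ref{lem:N}(iii), we can therefore fix $\delta$ so small that $\|S(x)\|$ is almost everywhere at most half of the least singular value of $DN(x/\delta)$. Then $DN(x/\delta)+S(x)$ has positive determinant and satisfies $\kappa\le C$. The theorem follows.
\end{proof}

\section{Removing poles}\label{sec:poles}

The next result plays the role of pole shifting in Runge's theorem. We enclose each pole in a thin horn leading to infinity, view the horn as a quasiconformal half-space, and apply Theorem~\ref{thm:interp} there.

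\begin{proposition}\label{prop:poles}
Let $G:\R^n\to\Rb$ be non-constant and $K$-quasimeromorphic, and let $A\subset\R^n$ be closed. Suppose that each pole $p\notin A$ is simple and is the endpoint of a half-line $L_p\subset\R^n\setminus A$, and that these half-lines form a locally finite family. Then there is a $CK$-quasimeromorphic map $F:\R^n\to\Rb$ which equals $G$ on $A$ and has no poles outside $A$.
\end{proposition}

On the open set $V=\R^n\setminus(A\cup\mathcal B(G))$, the map $G$ is a local homeomorphism into $\Rb$. We give $V$ the smooth structure and the Riemannian metric pulled back by $G$ from the round sphere.

Since $\mathcal B(G)$ is nowhere dense and disconnects no ball, each $L_p$ can be replaced by a path in $V$ which runs from $p$ to $\infty$ and stays within distance $1$ of $L_p$. As $n\ge3$, general position in the smooth manifold $V$ lets us make these paths smoothly embedded and pairwise disjoint. We prolong each one slightly past $p$. This gives a locally finite family of disjoint arcs $\gamma_p\subset V$, each closed in $\R^n$. Choose pairwise disjoint open neighbourhoods $U_p\subset V$ of these arcs, again forming a locally finite family. Then $p$ is the only pole in $U_p$.

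Let $\HH'=\{x_n>-\frac12\}$, and let $e_n=(0,\dots,0,1)$.

\begin{lemma}\label{lem:horn}
For each pole $p\notin A$ there is a $CK$-quasiconformal embedding $\Sigma:\HH'\to U_p$ such that $\Sigma(e_n/2)=p$, the set $\Sigma(\HH)$ is closed in $\R^n$, and $T=G\circ\Sigma$ has the following properties. It is a smooth orientation-preserving local diffeomorphism, it satisfies $\kappa(DT)\le C$ away from its pole, and $\nu(T)$ is bounded on $\partial\HH$.
\end{lemma}

\begin{proof}
Omit the endpoint of $\gamma_p$, and parametrize the rest by arclength in $V$ as $\gamma:I\to V$. Here $I=(\ell_-,\ell_+)$, $\gamma(0)=p$, and $\gamma(\ell)\to\infty$ as $\ell\to\ell_+$. We allow $\ell_+$ to be finite. The normal exponential map, taken with respect to an orthonormal frame along $\gamma$, gives a smooth embedding
\[ \widetilde\Phi:O\to U_p,\qquad \widetilde\Phi(0,\ell)=\gamma(\ell), \]
of an open set $O\subset\R^{n-1}\times I$ containing the axis $\{0\}\times I$. The map $\Phi=G\circ\widetilde\Phi$ is conformal at the points of the axis, and we choose the frame so that it preserves orientation. After shrinking $O$, we have
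\[ |v|<1,\qquad |\widetilde\Phi(v,\ell)-\gamma(\ell)|<1,\qquad \kappa(D\Phi(v,\ell))\le2\qquad\text{for }(v,\ell)\in O. \]
Fix $\ell_0\in(0,\ell_+)$, and for $\ell\ge\ell_0$ let $\mu(\ell)=1+\nu(\Phi)(0,\ell)$. Shrinking $O$ again, we may assume that
\begin{equation}\label{eq:thin}
\nu(\Phi)(v,\ell)\le\mu(\ell)\quad\text{and}\quad|v|<1/\mu(\ell)\qquad\text{for }(v,\ell)\in O\text{ with }\ell\ge\ell_0.
\end{equation}

By \cite[VI.2, Theorem 2]{Ste}, there is a smooth function on $O$ which is comparable to the distance $\Delta$ to $\R^n\setminus O$, and whose derivatives of order $j=1,2$ are bounded by $C\Delta^{1-j}$. Restricting a small multiple of it to the axis, we get a smooth function $\rho$ on $I$ with
\[ 0<\rho(\ell)<\Delta(0,\ell),\qquad|\rho'|\le1,\qquad|\rho\rho''|\le1. \]
In particular $\rho(\ell)$ is at most $1$, at most the distance from $\ell$ to the ends of $I$, and at most $1/\mu(\ell)$ when $\ell\ge\ell_0$. The solution of $\ell'(s)=\rho(\ell(s))$ with $\ell(0)=0$ is therefore a diffeomorphism $\R\to I$. The map
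\[ \Theta(v,s)=\big(\rho(\ell(s))\,v,\ \ell(s)\big) \]
embeds the cylinder $\{|v|<1\}\times\R$ in $O$. A calculation gives
\begin{equation}\label{eq:Theta}
D\Theta=\rho\begin{pmatrix}\mathrm{Id}&\rho'v\\0&1\end{pmatrix},\qquad\|D^2\Theta\|\le C\rho,
\end{equation}
so $\kappa(D\Theta)\le C$ and $\nu(\Theta)\le C$.

Next, for $x\in\HH'$ put $w=x+e_n/2$ and
\[ \Lambda(x)=\Big(\frac{(w_1,\dots,w_{n-1})}{|w|+w_n},\ \log|w|\Big). \]
The first component is the stereographic projection of $w/|w|$. So $\Lambda$ is an orientation-preserving diffeomorphism of $\HH'$ onto the cylinder, with $\kappa(D\Lambda)\le2$ and $\Lambda(e_n/2)=0$. By homogeneity, $\|D\Lambda\|$ and $\nu(\Lambda)$ are at most $C/|w|$, and hence are bounded on $\HH$.

We set $\Sigma=\widetilde\Phi\circ\Theta\circ\Lambda$, so that $T=\Phi\circ\Theta\circ\Lambda$ and $\kappa(DT)\le C$. Locally $\Sigma$ is the composition of $T$ with a branch of $G^{-1}$, so it is $CK$-quasiconformal. As $x\to\infty$ in $\HH$ we have $\ell\to\ell_+$ and hence $\Sigma(x)\to\infty$. Thus $\Sigma(\HH)$ is closed.

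Finally, the chain rule gives
\[ \nu(T_1\circ T_2)\le\nu(T_1)\,\|DT_2\|\,\kappa(DT_2)+\kappa(DT_1)\,\nu(T_2). \]
With \eqref{eq:thin} and \eqref{eq:Theta}, this shows that $\nu(\Phi\circ\Theta)\le C\mu\rho+C\le C$ where $\ell\ge\ell_0$. A second application bounds $\nu(T)$ outside a compact subset of $\partial\HH$. The only pole of $T$ is $e_n/2$, so $\nu(T)$ is continuous on $\partial\HH$, and is bounded on that compact set as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poles}]
For each pole $p\notin A$, let $\Sigma_p$ and $T_p$ be given by Lemma~\ref{lem:horn}, and let $E_p$ be obtained from $T_p$ by Theorem~\ref{thm:interp}. Define
\[ F=\begin{cases}E_p\circ\Sigma_p^{-1}&\text{on }\Sigma_p(\HH),\\ G&\text{elsewhere}.\end{cases} \]
The sets $\Sigma_p(\HH)$ are closed, disjoint and locally finite. They avoid $A$ and contain every pole of $G$ outside $A$. Each $E_p$ is finite, so $F$ has no poles outside $A$.

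The map $F\circ\Sigma_p$ equals $E_p$ on $\HH$ and $T_p$ on $\HH'\setminus\HH$. It is therefore locally Lipschitz and $C$-quasiregular on $\HH'$. Hence $F$ is $CK$-quasiregular on the open set $\Sigma_p(\HH')$. Every point outside the sets $\Sigma_p(\HH)$ has a neighbourhood on which $F=G$. This completes the proof.
\end{proof}

\section{Extending entire and meromorphic functions}\label{sec:ext}

\subsection{Extensions with poles}

Alexander's construction \cite{Ale}, applied to a triangulation by well-shaped simplices, produces quasimeromorphic maps; see Martio and Srebro \cite{MS} and Peltonen \cite{Pel}. We need a version with prescribed values on a closed set.

Let $A\subset\R^n$ be closed. Let $g:\R^n\to\Rb$ be continuous, and suppose that it is finite and locally Lipschitz on an open set $W\supset\overline{\R^n\setminus A}$. For $M\ge1$, we call the pair $(A,g)$ \emph{$M$-regular} if for each point of $\partial A$ there are a ball $U\subset W$ about that point, an integer $k$ and a number $\lambda_U>0$ such that:
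\begin{itemize}
\item $A\cap U$ is the intersection of $U$ with a union of faces of level $k$;
\item $g$ is $\lambda_U$-Lipschitz on $U$;
\item if $\Gamma$ is a face of level $k$ with $\Gamma\cap U\subset\partial A$, then $g|_{\Gamma\cap U}$ is $C^1$ and $|Dg(x)v|\ge\lambda_U|v|/M$ for all $x\in\Gamma\cap U$ and all $v$ tangent to $\Gamma$.
\end{itemize}
Only $M$ is required to be uniform.

\begin{proposition}\label{prop:fill}
Let $(A,g)$ be $M$-regular, and let $g$ be $K$-quasimeromorphic in the interior of $A$. Then there is a $K'$-quasimeromorphic map $G:\R^n\to\Rb$ which equals $g$ on $A$ and whose poles outside $A$ are simple. Here $K'$ depends only on $n$, $M$ and $K$.
\end{proposition}

\begin{proof}
In this proof, constants may depend on $M$ as well as on $n$. Cover $W$ by the balls $U$ above, together with balls $U\subset W\setminus\partial A$ on which $g$ has some Lipschitz constant $\lambda_U>0$. Take a locally finite partition of unity $(\theta_j)$ on $W$, with $\theta_j$ compactly supported in a ball $U_j$ of this cover, and put $\lambda=\sum_j\theta_j\lambda_{U_j}$.

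Let $\varepsilon>0$ be a small constant, to be fixed below. Apply Lemma~\ref{lem:tri} with a sufficiently small function $\eta$. By part (iii) of that lemma, $A$ is a subcomplex. We subdivide barycentrically once, so that each simplex meets $A$ in a single face or not at all. If $\eta$ is small enough, then every $n$-simplex $\sigma\not\subset A$ lies in each $U_j$ for which $\theta_j$ does not vanish identically on $\sigma$. Writing $\lambda_\sigma=\min_\sigma\lambda$ and using continuity, we may thus arrange that:
\begin{enumerate}[(1)]
\item $\lambda\le2\lambda_\sigma$ on $\sigma$, and $g$ is $\lambda_\sigma$-Lipschitz on $\sigma$;
\item on the face $\tau=\sigma\cap A$ the map $g$ is $C^1$, and its derivative along $\tau$ has singular values at least $\lambda_\sigma/M$ and oscillation at most $\varepsilon\lambda_\sigma$.
\end{enumerate}

We now assign a value $w(v)$ to each vertex $v$ of these simplices. If $v\in A$, put $w(v)=g(v)$. Enumerate the other vertices and treat them in turn. Let $s(v)$ be the least diameter of an $n$-simplex containing $v$. For each such simplex, the values already assigned to its other vertices span a proper affine subspace. There are at most $C$ of these subspaces. Comparing volumes, we can choose $w(v)$ within distance $\lambda(v)s(v)$ of $g(v)$ and at distance at least $\lambda(v)s(v)/C$ from all of them.

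Let $L_\sigma$ be the affine map with these values at the vertices of $\sigma$. By (2) and Lemma~\ref{lem:tri}(i), the error $e=g-L_\sigma$ is $C\varepsilon\lambda_\sigma$-Lipschitz on $\tau$. Order the vertices of $\sigma$ by listing those of $\tau$ first, and then the others in the order in which they were treated. For small $\varepsilon$, the value at each vertex after the first is at distance at least $\lambda_\sigma\diam\sigma/C$ from the affine span of the earlier values. By (1), any two of the values are within $C\lambda_\sigma\diam\sigma$ of each other. It follows that
\begin{equation}\label{eq:fat}
\text{all singular values of $DL_\sigma$ are comparable to $\lambda_\sigma$,}
\end{equation}
with constants independent of $\varepsilon$.

Extend $e$ to $\sigma$ by
\[ e(tx+(1-t)y)=t\,e(x),\qquad 0\le t\le1, \]
where $x\in\tau$ and $y$ lies in the opposite face. If $\tau$ is empty, take $e=0$. Since $e$ vanishes at the vertices of $\tau$, this extension is again $C\varepsilon\lambda_\sigma$-Lipschitz. Extend it to $\R^n$ by composing with the nearest point projection onto $\sigma$. By \eqref{eq:fat}, we can fix $\varepsilon$, depending only on $n$ and $M$, so that the Lipschitz constant of $e$ is at most half of the least singular value of $DL_\sigma$. Then $\Psi_\sigma=L_\sigma+e$ is a homeomorphism of $\R^n$, and $\Psi_\sigma/\lambda_\sigma$ is $C$-bi-Lipschitz. The maps $\Psi_\sigma|_\sigma$ agree with each other on common faces, and agree with $g$ on $A$.

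It remains to correct the orientations. Let $b$ be the barycentre of $\sigma$, and define the radial reflection
\[ \iota_\sigma(b+r(x-b))=b+(x-b)/r,\qquad x\in\partial\sigma,\quad 0<r\le1, \]
with $\iota_\sigma(b)=\infty$. It fixes $\partial\sigma$ pointwise, reverses orientation and satisfies $\kappa(D\iota_\sigma)\le C$. Put $G=g$ on $A$, and on each $n$-simplex $\sigma\not\subset A$ put
\[ G=\begin{cases}\Psi_\sigma&\text{if $\Psi_\sigma$ preserves orientation},\\ \Psi_\sigma\circ\iota_\sigma&\text{otherwise}.\end{cases} \]
Then $G$ is continuous, and is $C$-quasiconformal in the interior of each $\sigma$. In particular the new poles are simple. The boundaries of these simplices form a closed set of measure zero, near which $G$ is locally Lipschitz. Hence $G$ is quasimeromorphic, with the stated bound.
\end{proof}

\subsection{Critical points and poles}

Let $f$ be a non-constant meromorphic function on $\C$. We bring $f$ into a standard form near each of its critical points and poles. Call a point \emph{dyadic} if its coordinates are dyadic rationals.

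\begin{lemma}\label{lem:normal}
There is a $C$-quasiconformal map $\chi:\C\to\C$ such that $f_1=f\circ\chi$ has the following properties. Let $S$ be the set of branch points and poles of $f_1$.
\begin{enumerate}[(i)]
\item Each $c\in S$ is dyadic, and near $c$ we have $f_1(z)=M_c(\varphi(z-c)^{d_c})$, where $d_c\in\N$ and $M_c$ is an affine map or a map $w\mapsto\alpha/w$.
\item Near each point of $\C\setminus S$, there is an integer $k$ such that $f_1$ is smooth, with invertible derivative and $\kappa(Df_1)\le C$, on each closed dyadic square of side $2^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a locally finite family of disjoint small discs about the critical points and poles of $f$. The map $\chi$ will be the identity outside a compact subset of each disc. Let $c_0$ be the centre of one of them. There $f=M\circ\psi^d$, where $M$ is as in (i), $\psi^d$ denotes the $d$th power, and $\psi$ is conformal with $\psi(c_0)=0$ and $\psi'(c_0)=1$.

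The difference $\psi^{-1}(z-c_0)-z$ vanishes to second order at $c_0$. Cut it off in a very small disc, add the identity, and then precompose with a diffeomorphism which is a very small translation near $c_0$. This gives a diffeomorphism $\chi_1$, supported in our disc and $C^1$-close to the identity, such that $\psi(\chi_1(z))=z-c$ in a disc $B$ about a dyadic point $c$.

Write $\varphi(re^{i\theta})=re^{i\theta+u(\theta)}$. The function $u=u_1+iu_2$ is continuous and periodic, it is smooth on each interval $[j\pi/2,(j+1)\pi/2]$, and $1+u_2'\ge1/C$. Let $\omega:\R\to[0,1]$ be smooth, equal to $1$ near $-\infty$ and to $0$ on an interval $[s_0,\infty)$, where $e^{s_0}$ is less than the radius of $B$. Define
\[ \chi_2(c+e^{s+i\theta})=c+e^{s+i\theta+\omega(s)u(\theta)}. \]
In the coordinates $(s,\theta)$ its derivative is
\[ \begin{pmatrix}1+\omega'u_1&\omega u_1'\\ \omega'u_2&1+\omega u_2'\end{pmatrix}. \]
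We take $|\omega'|$ small, so that this matrix has positive determinant and $\kappa\le C$. Then $\chi_2$ is $C$-quasiregular and is the identity outside $B$, so it is a homeomorphism. It equals $c+\varphi(z-c)$ near $c$, and away from $c$ it is smooth on each closed quadrant with vertex $c$. We take $\chi=\chi_1\circ\chi_2$ in this disc.
\end{proof}

\subsection{Constructing the map}

Let $f_1$ and $S$ be as in Lemma~\ref{lem:normal}. Choose a locally finite family of pairwise disjoint balls $B_c\subset\R^n$, centred at the points $c\in S$, such that the formula in Lemma~\ref{lem:normal}(i) holds on $B_c\cap\C$. Given $c$, write $d=d_c$ and take $k$ so large that $c\in2^{-k}\Z^n$ and
\[ A_c:=c+2^{-k}D_d\subset B_c. \]
Extend $M_c$ to an orientation-preserving M\"obius map of $\Rb$, and define
\[ g_c(x)=M_c\big((2^{-k}d)^d\,P_d(2^k(x-c))\big). \]
By Lemma~\ref{lem:power} and the homogeneity of $\varphi$, the map $g_c$ is $C$-quasimeromorphic and equals $f_1$ on $B_c\cap\C$. Its only possible pole is $c$. Set
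\[ A=\C\cup\bigcup_{c\in S}A_c. \]

\begin{lemma}\label{lem:regular}
There is a map $g$, equal to $f_1$ on $\C$ and to $g_c$ on each $A_c$, such that $(A,g)$ is $C$-regular.
\end{lemma}

\begin{proof}
Let $\pi:\R^n\to\C$ be the orthogonal projection. By changing $f_1$ in a small disc about each pole, inside the corresponding $A_c$, we obtain a locally Lipschitz map $f_2:\C\to\C$. Let $\theta_c:\R^n\to[0,1]$ be smooth, compactly supported in $B_c$, and equal to $1$ near $A_c$. Define
\[ g=\theta_cg_c+(1-\theta_c)\,f_2\circ\pi\quad\text{on } B_c, \]
and $g=f_2\circ\pi$ elsewhere. This map has the stated values, and is locally Lipschitz away from the poles of $f_1$. The set $A$ is locally a union of faces of some level.

Near a point of $\partial A_c$ we have $g=g_c$. The map $P_d$ is locally $C$-Lipschitz near $\partial D_d$. By Lemma~\ref{lem:power}(iii) and (iv), its derivative there is bounded below by $1/C$ along the faces in $\C$ and in $\partial D_d$. Composing with M\"obius maps changes these two bounds by almost the same factor in a small ball. So the conditions for $C$-regularity hold at this point.

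Any other point $z\in\partial A$ lies in $\C$, outside all the $A_c$, and Lemma~\ref{lem:normal}(ii) applies. The derivatives of $f_1$ at $z$ in two adjacent squares agree along the common edge. Hence the singular values of all these derivatives are comparable to a single number $\lambda$, and $f_2\circ\pi$ is $C\lambda$-Lipschitz near $z$. If $z\in B_c$, then $g_c$ is also $C\lambda$-Lipschitz near $z$. Indeed, by Lemma~\ref{lem:power}(ii) and (iii), the singular values of $DP_d$ are comparable to those of the derivative of $P_d|_\C$. The remaining term of $Dg$ is $(g_c-f_2\circ\pi)\,D\theta_c$, which is continuous and vanishes at $z$. So $g$ is $C\lambda$-Lipschitz near $z$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (a) is a special case of part (b), which we prove first. By Lemma~\ref{lem:regular} and Proposition~\ref{prop:fill}, there is a $C$-quasimeromorphic map $G$ which equals $g$ on $A$ and has only simple poles outside $A$.

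Write such a pole as $p=(z,y)\in\C\times\R^{n-2}$. Then $y\ne0$, and we put $L_p=\{(z,sy):s\ge1\}$. This half-line avoids $\C$. It also avoids each $A_c$, because $A_c$ is convex, is symmetric under $y\mapsto-y$, and does not contain $p$. Since $|x|\ge|p|$ on $L_p$, these half-lines form a locally finite family. Proposition~\ref{prop:poles} now gives a $C$-quasimeromorphic map $F_1$ which equals $g$ on $A$ and has no poles outside $A$. Thus $F_1=f_1$ on $\C$, and all poles of $F_1$ lie in $\C$.

Let $X$ be a $C$-quasiconformal extension of $\chi$ to $\R^n$, as in section~\ref{sec:qr}. Then $F=F_1\circ X^{-1}$ equals $f_1\circ\chi^{-1}=f$ on $\C$ and has no poles outside $\C$. This proves (b).

For (c), compose $f$ on both sides with M\"obius maps, all of which extend to $\Rb$, so that $f(z)=z+O(1)$ as $z\to\infty$. The set $S$ is now finite. Let $f^{-1}$ be the branch fixing $\infty$. Cutting off $f^{-1}(z)-z$ in a large annulus, we can modify $\chi$ near $\infty$, by a diffeomorphism with derivative close to the identity, so that $f_1(z)=z$ for $|z|\ge R$. We take $R$ so large that all the balls $B_c$ lie in $\{|x|<R\}$. Add to $A$ the set $A_\infty=\R^n\setminus(-R',R')^n$, where $R'>R$ is an integer. In the proof of Lemma~\ref{lem:regular}, use the identity map as $g_\infty$, with a cut-off function supported in $\{|x|>R\}$. The same argument shows that the resulting pair is $C$-regular. The map $G$ from Proposition~\ref{prop:fill} is then the identity near $\infty$, so it is a $C$-quasiregular self-map of $\Rb$. The required extension is $G\circ X^{-1}$.
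\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qr}]
Constant maps extend trivially. Write any other map as $f\circ\psi$, with $f$ entire and $\psi$ $K$-quasiconformal. Extend $f$ by Theorem~\ref{thm:main}(a), extend $\psi$ as in section~\ref{sec:qr}, and compose the extensions.
\end{proof}

\section{Extending immersions}\label{sec:imm}

Propositions~\ref{prop:poles} and~\ref{prop:fill} do not require the given map to take its values in a plane. They therefore also give the following result.

\begin{theorem}\label{thm:imm}
Let $n\ge3$ and $1\le m<n$, and let $f:\R^m\to\R^n$ be a $C^1$ immersion. Suppose that the ratio of the largest to the least singular value of $Df$ is everywhere at most $M$. Then $f$ extends to a quasiregular map $\R^n\to\R^n$ whose dilatation depends only on $n$ and $M$.
\end{theorem}

\begin{proof}
Let $\pi:\R^n\to\R^m$ be the orthogonal projection. As $Df$ is continuous, the pair $(\R^m,f\circ\pi)$ is $2M$-regular. Apply Proposition~\ref{prop:fill}, and then apply Proposition~\ref{prop:poles} with half-lines perpendicular to $\R^m$ and pointing away from it.
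\end{proof}

For example, every conformal immersion $\C\to\R^3$ extends to a quasiregular self-map of $\R^3$ with an absolute bound on the dilatation, whatever its self-intersections.

\begin{rem}
Our construction does not control the growth of the extension. We do not know whether an entire function of finite order always has an extension of finite order, or whether polynomials have extensions of polynomial type with dilatation independent of the degree. We also leave open the extension of arbitrary quasiregular maps of $\R^m$ for $m\ge3$. In that case the branch set is not discrete, and we have no substitute for Lemma~\ref{lem:normal}.
\end{rem}

\end{document}
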